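# The optimal rate in Weyl's metric equidistribution theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every increasing sequence of positive integers $(n_j)$ and almost every $x$, we prove that the discrepancy of $(n_jx)$ modulo one satisfies
$$ND_N\ll\sqrt{N\log N}\,(\log\log N)^{3/2+\varepsilon}.$$
This fails for $\varepsilon=0$. More precisely, we give a necessary and sufficient integral test. The best previous upper bound was R. C. Baker's $\sqrt N(\log N)^{3/2+\varepsilon}$, from 1981.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. The discrepancy of $t_1,\dots,t_N\in\mathbb T$ is
$$D_N=\sup_{0\le a<b\le1}\Big|\frac1N\#\{j\le N:\{t_j\}\in[a,b)\}-(b-a)\Big|.$$
Given positive integers $n_1<n_2<\cdots$, let $D_N(x)$ be the discrepancy of $n_1x,\dots,n_Nx$. Weyl proved in 1916 that $D_N(x)\to0$ for almost every $x$. We determine the best rate valid for all sequences.

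### Previous results

Erdős and Koksma [EK] and Cassels [Ca] proved that $ND_N(x)\ll\sqrt N(\log N)^{5/2+\varepsilon}$ almost everywhere. Baker [Ba] lowered the exponent to $3/2+\varepsilon$ using the Carleson–Hunt theorem. In the other direction, Berkes and Philipp [BP] constructed a sequence with
$$\limsup_{N\to\infty}\frac{ND_N(x)}{\sqrt{N\log N\log\log N}}=\infty\quad\text{a.e.}$$
The optimal exponent of $\log N$ was thus known to lie in $[1/2,3/2]$. Aistleitner, Berkes and Tichy [ABT, §2] call its determination "one of the most fundamental problems in metric discrepancy theory".

More was known for one fixed periodic function $f$ of bounded variation and mean zero. Improving on Aistleitner, Berkes and Seip [ABS], Lewko and Radziwiłł [LR] proved
$$\sum_{j\le N}f(n_jx)\ll\sqrt{N\log N}\,(\log\log N)^{3/2+\varepsilon}\quad\text{a.e.}\tag{1}$$
They record the conjecture that $3/2$ can be replaced by $1/2$. The bound (1) does not control the discrepancy, where the interval depends on $x$ and $N$.

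### New results

**Theorem 1.** Let $\psi:\mathbb N\to(0,\infty)$ be nondecreasing.

(a) If $\sum_N 1/(N\psi(N)^2)<\infty$, then for every increasing sequence of positive integers,
$$ND_N(x)=o\big(\psi(N)\sqrt N\log\log N\big)\quad\text{for almost every }x.$$

(b) If the series diverges, there is an increasing sequence of positive integers such that
$$\limsup_{N\to\infty}\frac{\big|\sum_{j\le N}(\{n_jx\}-\frac12)\big|}{\psi(N)\sqrt N\log\log N}=\infty\quad\text{for almost every }x.$$
The same holds with $ND_N(x)$ in the numerator.

So the optimal exponent of $\log N$ is $1/2$, and that of $\log\log N$ is $3/2$. Part (b) also shows that (1) is sharp, which disproves the conjecture recorded in [LR].

We work in the setting used by Defant and Schoolmann [DS] for Helson's theorem. They derive almost everywhere statements from maximal inequalities on a compact group, and they show that this group may be chosen freely.

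Let $0\le\lambda_1<\lambda_2<\cdots\to\infty$. A *$\lambda$-Dirichlet group* is a compact abelian group $\mathbb G$ with a continuous homomorphism $\beta:\mathbb R\to\mathbb G$ of dense range, and with characters $h_{\lambda_j}$ satisfying $h_{\lambda_j}(\beta(t))=e^{-i\lambda_jt}$. The numbers $h_{\lambda_j}(\omega)=e(t_j)$ are the twists that define the vertical limits of a series $\sum a_je^{-\lambda_js}$. Let $D_n(\omega)$ be the discrepancy of $t_1,\dots,t_n$. We write $\mu$ for Haar probability measure on any compact group.

**Theorem 2.** There is an absolute constant $C$ such that, for every $\lambda$-Dirichlet group, every $N\ge16$ and every $\Lambda\ge C\sqrt{\log N}$,
$$\mu\Big\{\omega:\max_{n\le N}nD_n(\omega)>\Lambda\sqrt N\log\log N\Big\}\le C\big(\Lambda^{-2}+(\log N)^{-6}\big).$$

*Proof of Theorem 1(a) from Theorem 2.* For $\lambda_j=n_j$, the circle is a $\lambda$-Dirichlet group, with $t_j=n_jx$. The hypothesis gives $\sum_i\psi(2^i)^{-2}<\infty$, and so $\psi(2^i)^2/i\to\infty$ by monotonicity. Fix $\varepsilon>0$. Apply Theorem 2 with $N=2^{i+1}$ and $\Lambda=\varepsilon\psi(2^i)$ for large $i$, and use the Borel–Cantelli lemma. ∎

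### Method

We replace the circle by a Dirichlet group, in the sense of [DS], on which every dilation is invertible. We must then bound
$$\sup_y\Big|\sum_{h\le N^2}\frac{g_n(hx)e(hy)}h\Big|,$$
where $g_n$ is the exponential sum of the first $n$ points. As in [LR], we separate the small prime factors of $h$, at the cost of a factor $\log\log N$. Two new estimates treat what remains.

- Section 3 shows that averages of $|g_n|$ over dilations by large primes rarely exceed their typical size by much.
- Section 4 proves cancellation, uniformly in $y$, over those $h$ that have a prime factor in a suitable range.

The second argument lifts approximate frequencies along primes. That idea comes from work on Fourier uniformity of multiplicative functions, especially Walsh's [Wa]; see also [MRT, Pi]. We use no results from those papers.

## 2. The group

The joint law of the $h_{\lambda_j}$ does not depend on $\mathbb G$. Indeed, $\int\prod h_{\lambda_j}^{m_j}$ equals $1$ if $\sum m_j\lambda_j=0$, and $0$ otherwise.

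Let $\mathcal V\subset\mathbb R$ be the $\mathbb Q$-span of the $\lambda_j$. We work on the compact metrizable group $\Omega$ of all homomorphisms $x:\mathcal V\to\mathbb T$. It is a $\lambda$-Dirichlet group, with $\beta(t)(\xi)=-t\xi/2\pi$ and $t_j=x(\lambda_j)$. For $\xi\ne0$, the variable $x(\xi)$ is uniform on $\mathbb T$.

For rational $r\neq0$ put $(rx)(\xi)=x(r\xi)$. This is an automorphism of $\Omega$, so the operators $U_rf(x)=f(rx)$ are commuting unitaries on $L^2(\Omega)$.

It suffices to prove Theorem 2 when $N$ is a sufficiently large power of $2$. We assume this in Sections 2–5. Implied constants are absolute. Put
$$L=\log N,\qquad g_n(x)=\sum_{j\le n}e(x(\lambda_j)),\qquad g^*=\max_{n\le N}|g_n|.$$
Call a positive integer *rough* if it has no prime factor $\le L^{301}$.

The Carleson–Hunt inequality on Dirichlet groups [DS, Theorem 2.2], which builds on work of Duy and of Hedenmalm and Saksman, gives
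$$\Big\|\sup_n\Big|\sum_{j\le n}a_jh_{\lambda_j}\Big|\Big\|_2\ll\Big(\sum|a_j|^2\Big)^{1/2}.$$
In particular,
$$\|g^*\|_2\ll\sqrt N.\tag{2}$$

We also use the large sieve: if the points $\theta_i\in\mathbb T$ are $\gamma$-separated, then
$$\sum_i\Big|\sum_{h\le Z}a_he(h\theta_i)\Big|^2\le(Z+\gamma^{-1})\sum|a_h|^2.$$

## 3. Concentration of averages over dilations

In this section $\nu$ is a probability measure on the primes $p\le N^2$ with $\nu(p)\le L^{-300}$ for all $p$. Put $A=\sum_p\nu(p)U_p$. This operator is normal, and both $A$ and $A^*$ are contractions on every $L^q$, $1\le q\le\infty$.

**Lemma 3.** Let $G(x)=\sum_\xi\widehat G(\xi)e(x(\xi))\ge0$ be a trigonometric polynomial with $\int G=1$ and $\sum|\widehat G(\xi)|\le N$. For every measurable $\phi$ with $0\le\phi\le1$,
$$\|A(\phi\sqrt G)\|_2\le\|\phi\|_2+L^{-4}.$$

*Proof.* Put $k=\lceil L\rceil$ and $d=\lceil L^{10}\rceil$. Let $\nu_k$ be the law of a product of $k$ independent primes with law $\nu$.

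*Step 1: a trace estimate.* Fix $\xi\ne0$. For $z\in\Omega$, let $T_z$ be the operator on $L^2(\nu_k)$ with kernel $(a,b)\mapsto e(z(\xi/(ab)))$, and let $\tau(z)$ be its norm. We claim that
$$\|\tau\|_{2d}\le(2L^{-36})^k.\tag{3}$$
Expanding the trace gives
$$\int\tau^{2d}\le\int\operatorname{tr}(T_zT_z^*)^d\,dz=\mathbb P(\Sigma=0),\qquad \Sigma=\sum_{i=1}^d\frac{a_{i+1}-a_i}{a_ia_{i+1}b_i}.$$
Here $a_1,\dots,a_d,b_1,\dots,b_d$ are independent with law $\nu_k$, and $a_{d+1}=a_1$.

Draw the $2dk$ underlying primes one at a time, in the order just listed. Call a draw *forced* if either

- its prime has already appeared, or
- it belongs to some $b_i$ with $a_i\ne a_{i+1}$ and its prime divides $a_{i+1}-a_i$.

A nonzero integer of size at most $N^{2k}$ has at most $3kL$ prime factors. So, given the past, a draw is forced with probability at most $(2dk+3kL)L^{-300}\le L^{-288}$.

Suppose $\Sigma=0$. We show that at least $dk/4$ draws are forced. If $a_i=a_{i+1}$ for at least $d/2$ indices $i$, then at least $(d/2-1)k\ge dk/4$ draws are forced.

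Otherwise more than $dk/2$ draws belong to numbers $b_i$ with $a_i\ne a_{i+1}$. If such a draw is unforced, its prime must appear again later, since otherwise exactly one term of $\Sigma$ would have that prime in its reduced denominator. The later draw is forced. Distinct unforced draws have distinct primes, so again at least $dk/4$ draws are forced.

A union bound now gives $\mathbb P(\Sigma=0)\le2^{2dk}L^{-72dk}$, which proves (3).

*Step 2: an oscillatory integral.* Let $u$ be real and bounded, and let $a,b$ be independent with law $\nu_k$. The substitution $x=z/(ab)$ gives
$$\int e(x(\xi))(A^ku)^2\,dx=\int\mathbb E_{a,b}\,e\big(z(\xi/(ab))\big)\,u(z/b)\,u(z/a)\,dz.$$
The right side has modulus at most $\int\tau\cdot A^{*k}(u^2)$. By Hölder's inequality and (3),
$$\Big|\int e(x(\xi))(A^ku)^2\,dx\Big|\le(2L^{-36})^k\|u\|_2^{2-1/d}\|u\|_\infty^{1/d}.\tag{4}$$

*Step 3: a spectral cutoff.* Let $f=\phi\sqrt G$, so that $\|f\|_2\le1$ and $\|f\|_\infty\le\sqrt N$. Define
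$$\Psi=\sum_{i=0}^{d-1}(1-A^*A)^i,\qquad \Pi=(A^*A\Psi)^k=\big(1-(1-A^*A)^d\big)^k.$$
Then $0\le\Pi\le1$. For $0\le t\le1$ we have
$$t\big(1-(1-(1-t)^d)^k\big)\le kt(1-t)^d\le k/d.$$
The spectral theorem therefore gives
$$\|Af\|_2^2\le\langle\Pi f,f\rangle+k/d.\tag{5}$$

By normality, $\Pi f=A^ku$ with $u=A^{*k}\Psi^kf$. We have $\|u\|_2\le d^k$ and $\|u\|_\infty\le2^{dk}\sqrt N$. Apply (4) to each nonzero frequency of $G$:
$$\int G\,(\Pi f)^2\le\|\Pi f\|_2^2+2N(4d^2L^{-36})^k\le\langle\Pi f,f\rangle+N^{-1}.$$
On the other hand,
$$2\langle\Pi f,f\rangle=2\int\phi\,\sqrt G\,\Pi f\le\|\phi\|_2^2+\int G\,(\Pi f)^2.$$
Hence $\langle\Pi f,f\rangle\le\|\phi\|_2^2+N^{-1}$. Since $N^{-1}+k/d\le L^{-8}$, the lemma follows from (5). ∎

**Lemma 4.** For every integer $t\ge1$ and every $\theta\ge2$, there is a function $E\ge0$ with
$$\max_{n\le N}A^t|g_n|\le\sqrt N\,(7\theta+E),\qquad \|E\|_2\ll\theta^{-t}+L^{-3}.$$

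*Proof.* Let $I\subset\{1,\dots,N\}$ be a dyadic interval of length $2^{-i}N$. Put $g_I=\sum_{j\in I}e(x(\lambda_j))$, $u=|g_I|/\sqrt{|I|}$ and $\vartheta=2^{i/4}\theta$. For $s\ge0$ define
$$G_s=A^s(u^2),\qquad r_{s,I}=(A^su-\vartheta)_+.$$
Each $G_s$ satisfies the hypotheses of Lemma 3, and $A^su\le\sqrt{G_s}$. So $r_{s,I}=\phi\sqrt{G_s}$ with $0\le\phi\le\min(1,r_{s,I}/\vartheta)$.

Since $r_{s+1,I}\le Ar_{s,I}$, Lemma 3 gives
$$\|r_{s+1,I}\|_2\le\vartheta^{-1}\|r_{s,I}\|_2+L^{-4}.$$
It follows that $\|r_{t,I}\|_2\le\vartheta^{-t}+2L^{-4}$.

Every initial segment is a disjoint union of dyadic intervals of distinct lengths. Therefore
$$N^{-1/2}\max_nA^t|g_n|\le\theta\sum_i2^{-i/4}+\sum_i2^{-i/2}\max_{|I|=2^{-i}N}r_{t,I}.$$
The first term is at most $7\theta$. The second sum has $O(L)$ terms, and its $i$th term has $L^2$ norm at most $2^{-i/4}\theta^{-t}+2L^{-4}$. ∎

## 4. Cancellation uniformly in the frequency

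**Proposition 5.** Let $P,M$ be positive integers with
$$P^{100}\le M\le N^2,\qquad \log P\,\log M\ge10^7L\log L.$$
Let $\mathcal P$ be the set of primes in $(P,2P]$, and let $R=|\mathcal P|$. Suppose that $|\alpha_m|\le1$, and that $\alpha_m=0$ unless $m$ is rough. Then
$$\int_\Omega\sup_{y\in\mathbb T}\frac1R\sum_{p\in\mathcal P}\max_{n\le N}\Big|\sum_{m\le M}\alpha_mg_n(pmx)e(pmy)\Big|\,dx\ll M\sqrt N\,L^{-9}.$$

We first show that the corresponding average over products of many primes is small. We then show that a large average over one prime would force a large average over such products.

### 4.1. Notation

We remove the maximum over $n$ by the Rademacher–Menshov device. Let $c_j$ be the unit vector $(1+\log_2N)^{-1/2}(1_{j\in I})_I$, indexed by the dyadic intervals $I\subset\{1,\dots,N\}$. With $|\cdot|$ denoting the Euclidean norm, put
$$g(x)=\sum_{j\le N}c_je(x(\lambda_j)),\qquad F(x,y)=\frac1{M\sqrt N}\Big|\sum_{m\le M}\alpha_mg(mx)e(my)\Big|.$$
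For $w=(x,y)\in\Omega\times\mathbb T$ write $pw=(px,py)$. In this section $U_pf(w)=f(pw)$ and $A=R^{-1}\sum_{p\in\mathcal P}U_p$. Set
$$\delta=L^{-10},\quad\eta=L^{-300},\quad\Delta=\lceil\eta R\rceil,\quad k=\lceil100L/\log P\rceil,\quad K=2k.$$

By Cauchy–Schwarz, the maximum over $n$ in Proposition 5 is $\ll LM\sqrt N\,F(px,py)$. So it suffices to prove
$$\int_\Omega\sup_yAF(x,y)\,dx<5\delta.\tag{6}$$

The hypotheses imply $P\ge L^{10^6}$ and $K+1\le201L/\log P\le L$. Hence
$$(5/\eta)^{K+1}\le M^{1/100}.\tag{7}$$
Also $R\gg P/\log P$, so $\Delta\le2\eta R$.

### 4.2. Averages over products of $K$ primes

**Lemma 6.** For all $x$ outside a set of measure at most $1/N$,
$$\sup_yA^K(F^2)(x,y)\le7M^{-1/2}.$$

*Proof.* Let $\nu$ be the law of a product of $k$ independent uniform elements of $\mathcal P$. It is supported in $[1,Z]$, where $Z=(2P)^k\ge N^{100}$. By unique factorization and (7),
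$$Z\max\nu\le(2Pk/R)^k\le L^{3k}\le N.$$

We begin with Vinogradov's bilinear estimate. Given $\theta$, choose a reduced fraction $a/q$ with $q\le Z$ and $|\theta-a/q|\le1/(qZ)$. As $h$ runs over $\lceil q/2\rceil$ consecutive integers, the points $h\theta$ are $1/(2q)$-separated. At most $3Z/q$ such blocks cover $[1,Z]$. Cauchy–Schwarz and the large sieve give
$$\Big|\sum_{h,h'}\nu(h)\nu(h')e(hh'\theta)\Big|\le\frac{3Z}{\sqrt q}\sum_h\nu(h)^2\le\frac{3N}{\sqrt q}.$$
Call $\theta$ *resonant* if $\|q\theta\|\le N^{-100}$ for some $1\le q\le N^6$. If $\theta$ is not resonant, the sum above is at most $3N^{-2}$.

To each quadruple $(m,m',j,j')$, with $m,m'\le M$ rough and $j,j'\le N$, attach
$$\xi=m\lambda_j-m'\lambda_{j'},\qquad b=m-m',\qquad\theta=x(\xi)+by.$$
Expanding $F^2$ yields
$$A^K(F^2)(x,y)\le\frac3N+\frac{\#\{\text{quadruples with resonant }\theta\}}{M^2N}.\tag{8}$$

There are at most $N^6$ quadruples. Let $\Xi$ be the set of nonzero numbers of the form $\xi_1$ or $b_2\xi_1-b_1\xi_2$, formed from one or two quadruples. Discard all $x$ for which $\|x(q\xi)\|\le N^{-90}$ for some $\xi\in\Xi$ and some $1\le q\le N^{12}$. The discarded set has measure at most $4N^{24-90}$.

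Fix a remaining $x$ and any $y$. A resonant quadruple with $b=0$ must have $\xi=0$. For two resonant quadruples, with denominators $q_1$ and $q_2$, eliminating $y$ gives
$$\big\|x\big(q_1q_2(b_2\xi_1-b_1\xi_2)\big)\big\|\le2N^{8-100}.$$
Hence $b_2\xi_1=b_1\xi_2$. So there is a single real number $r$ such that every resonant quadruple satisfies $\xi=br$, that is,
$$m(\lambda_j-r)=m'(\lambda_{j'}-r).\tag{9}$$

At most $M^2$ solutions of (9) have $\lambda_j=r$. We count the others with a random character, as in [LR]. Let $\chi$ be a Haar-random character of the multiplicative group generated by the $m$ and the nonzero $\lambda_j-r$. Put
$$S_1=\sum_{m\le M\text{ rough}}\chi(m),\qquad S_2=\sum_{j\le N,\ \lambda_j\ne r}\chi(\lambda_j-r).$$
The number of remaining solutions is $\mathbb E|S_1S_2|^2$.

Let $s=\lceil L\rceil$. A rough integer $n$ with $v$ prime factors, counted with multiplicity, has at most $s^v\le\sqrt n$ ordered factorizations into $s$ factors. Hence $\mathbb E|S_1|^{2s}\le M^{3s/2}$. Since $|S_2|\le N$ and $\mathbb E|S_2|^2\le N$, Hölder's inequality gives
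$$\mathbb E|S_1S_2|^2\le M^{3/2}N^{1+1/s}\le3M^{3/2}N.$$
So the right side of (8) is at most $4/N+3M^{-1/2}\le7M^{-1/2}$. ∎

### 4.3. Lines and roots

For $p\in\mathcal P$, a *$p$-line* is a coset of $p^{-1}\mathbb Z/\mathbb Z$ in $\mathbb T$. We call $p$ its *direction*. Distinct lines of the same direction are disjoint, and lines of different directions meet in at most one point.

**Lemma 7.** Let $\mathcal L$ be a finite family of lines whose union is covered by at most $M^{1/25}$ arcs of length $1/M$. Then one can order $\mathcal L$, and choose a *root* $r(\ell)\in\ell$ on each line, so that:

(i) for each $\ell$, the later lines that meet $\ell\setminus\{r(\ell)\}$ have fewer than $\Delta$ distinct directions;

(ii) each point lies on at most $\Delta$ lines of which it is not the root.

*Proof.* We claim that every nonempty subfamily contains a line $\ell$, with a point $r\in\ell$, such that the other lines of the subfamily meeting $\ell\setminus\{r\}$ have fewer than $\Delta$ directions. Removing such lines successively gives (i). For (ii), apply (i) to the earliest line through the given point that is not rooted there.

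Suppose the claim fails for some subfamily. Put $s=\lfloor\log M/(5\log P)\rfloor\ge20$. Fix a line $\ell_1$ of the subfamily, with direction $p_1$, and a point $y_0\in\ell_1$.

Given $\ell_i$ and $y_{i-1}\in\ell_i$, choose a line $\ell_{i+1}$ of the subfamily that meets $\ell_i$ at a point $y_i\ne y_{i-1}$ and has a direction $p_{i+1}\notin\{p_1,\dots,p_i\}$. There are at least $\Delta-i+1$ choices for $p_{i+1}$. After $s$ steps choose $y_{s+1}\in\ell_{s+1}\setminus\{y_s\}$. Then
$$y_{s+1}-y_0=\sum_{i=1}^{s+1}\frac{a_i}{p_i},\qquad p_i\nmid a_i,$$
and this fraction has exact denominator $p_1\cdots p_{s+1}$.

At least $\binom\Delta s$ different sets of primes occur, and
$$\binom\Delta s\ge(\Delta/s)^s\ge P^{s/2}>M^{1/25}.$$
Endpoints from different sets are distinct, so they are at distance at least $(2P)^{-2s-2}>1/M$. This contradicts the covering hypothesis. ∎

Let $\Gamma$ be the subgroup of $\mathbb T$ of order $\prod_{p\in\mathcal P}p$. Every line lies in a single coset of $\Gamma$. For $X\subset\Omega\times\mathbb T$, write $X(x)$ for its fibre over $x$, and put
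$$X'=\{w:\ pw\in X\text{ for at least }2\Delta\text{ primes }p\in\mathcal P\}.$$
Call $X$ *$(T,j)$-thin* if each fibre is covered by at most $T$ arcs of length $1/(MP^j)$.

**Lemma 8.** If $X$ is $(T,j)$-thin and $T\le M^{1/100}$, then $X'$ is $(5T/\eta,j+1)$-thin.

*Proof.* Fix $x$ and put $\rho=1/(MP^j)$. Let $E_p$ be the union of the arcs covering $X(px)$, each enlarged by a factor $5$ about its centre. Consider all $p$-lines that multiplication by $p$ maps into $E_p$, for $p\in\mathcal P$. Their union is covered by $2P^2T\le M^{1/25}$ arcs of length $1/M$. Let $E$ be the set of points lying on at least $2\Delta$ of these lines.

Apply Lemma 7 in each coset of $\Gamma$. By (ii), each point of $E$ is the root of at least $\Delta$ lines. Counting lines and integrating over the cosets gives
$$\Delta\,\mu(E)\le\sum_p\frac{\mu(E_p)}p\le\frac{5RT\rho}P.$$
Partition $\mathbb T$ into arcs of length $\rho/P$. Every such arc that meets $X'(x)$ is contained in $E$. So there are at most $5RT/\Delta\le5T/\eta$ of them. ∎

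### 4.4. Lifting

Let $X_0$ be compact and $(5/\eta,0)$-thin, and define $X_{j+1}=X_j'$. These sets are compact. By Lemma 8 and (7),
$$X_j\text{ is }(M^{1/100},j)\text{-thin for }0\le j\le K.\tag{10}$$

Call $\mathcal C=\{x\}\times(y+\Gamma)$ a *cell*, where $(x,y)\in\Omega\times[0,1/|\Gamma|)$, and write $d\mathcal C=dx\,dy$. Thus
$$\int f=\int\sum_{w\in\mathcal C}f(w)\,d\mathcal C.$$
Because dilation is invertible on $\Omega$, the fibres of the map $w\mapsto pw$ are exactly the $p$-lines in the cells.

Fix $j<K$. Call a $p$-line $\ell$ *active* if the point $p\ell$ lies in $X_j$. By (10), the active lines in a cell are covered by $2P^2M^{1/100}\le M^{1/25}$ arcs of length $1/M$. Order them and choose roots by Lemma 7. Only finitely many patterns of active lines can occur, so these choices can be made measurably.

Let $Y_{j,p}$ be the set of those roots of active $p$-lines that lie in $X_{j+1}$. Define
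$$V_{j,p}f=\sqrt p\;1_{Y_{j,p}}U_pf,\qquad V_j=\frac1R\sum_{p\in\mathcal P}V_{j,p}.$$
The set $Y_{j,p}$ meets each $p$-line at most once, so $V_{j,p}$ is a contraction on $L^2(\Omega\times\mathbb T)$. The function $V_jf$ vanishes outside $X_{j+1}$. From the definition and Lemma 7(ii),
$$\|V_jf\|_\infty\le\sqrt{2P}\,\|f\|_\infty,\qquad V_j1_{X_j}\ge\tfrac12\sqrt P\,A1_{X_j}\ \text{ on }X_{j+1}.\tag{11}$$

**Lemma 9.** Let $1\le j<K$, and let $\phi\ge0$ be an $L^2$ function vanishing outside $X_j$. Then
$$\|V_{j-1}^*\phi\|_2^2\le\|V_j\phi\|_2^2+6\sqrt\eta\,\|\phi\|_2^2.$$

*Proof.* Expand the left side as a sum over pairs $p,q\in\mathcal P$. The terms with $p=q$ contribute at most $\|\phi\|_2^2/R\le\sqrt\eta\,\|\phi\|_2^2$.

We have $U_p^*f(x,y)=p^{-1}\sum_{py'=y}f(x/p,y')$. This formula shows that $U_qU_p^*=U_p^*U_q$ for $p\ne q$. Hence, for $p\ne q$,
$$\langle V_{j-1,p}^*\phi,V_{j-1,q}^*\phi\rangle=\sqrt{pq}\int(1_{Y_{j-1,p}}\phi)(qw)\,(1_{Y_{j-1,q}}\phi)(pw)\,dw.\tag{12}$$

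From now on, active lines, their order and their roots refer to $X_j$. Give an active $p$-line the weight $a(\ell)=\sqrt p\,\phi(p\ell)$. Then
$$\int\sum_{\ell\subset\mathcal C}a(\ell)^2\,d\mathcal C=R\|\phi\|_2^2.\tag{13}$$

Call an active $p$-line and an active $q$-line, $p\ne q$, *linked* if they meet at a point $w$ with $qw\in Y_{j-1,p}$ and $pw\in Y_{j-1,q}$. By (12), the terms with $p\ne q$ contribute
$$\frac2{R^2}\int\sum_{\{\ell,\ell'\}\text{ linked in }\mathcal C}a(\ell)a(\ell')\,d\mathcal C.\tag{14}$$
Multiplication by $q$ maps a $p$-line bijectively onto a $p$-line, and the image meets $Y_{j-1,p}$ at most once. So *each line is linked to at most one line of each other direction.*

Call a linked pair *good* if its common point lies in $X_{j+1}$ and is the root of both lines. For $w\in X_{j+1}$ we have
$$V_j\phi(w)=\frac1R\sum_{r(\ell)=w}a(\ell).$$
So the good pairs contribute at most $\|V_j\phi\|_2^2$ to (14).

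Orient each remaining pair as follows. If the common point is the root of one of the two lines, orient the pair away from such a line. Otherwise orient it from the earlier line to the later one.

A line $\ell$ has at most $2\Delta$ outgoing pairs of the first kind. If $r(\ell)\notin X_{j+1}$, this holds because fewer than $2\Delta$ active lines pass through $r(\ell)$. If $r(\ell)\in X_{j+1}$, the other line is not rooted there, and Lemma 7(ii) applies.

By Lemma 7(i) and the italicized statement, $\ell$ has at most $\Delta$ outgoing pairs of the second kind. It has at most $R$ incoming pairs. Cauchy–Schwarz now gives, in each cell,
$$\sum_{\ell\to\ell'}a(\ell)a(\ell')\le\sqrt{3\Delta R}\,\sum_\ell a(\ell)^2.$$
By (13), these pairs contribute at most $2\sqrt{3\Delta/R}\,\|\phi\|_2^2\le5\sqrt\eta\,\|\phi\|_2^2$ to (14). ∎

### 4.5. Proof of Proposition 5

Suppose that (6) fails. Define $B\ge0$ by
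$$B(x)^2=\frac1{MN}\sum_{m\le M}|g(mx)|^2.$$
Then $\int B^2=1$, $F(x,y)\le B(x)$ and $\int F(x,y)^2dy\le B(x)^2/M$. The function $F(x,\cdot)$ has Lipschitz constant at most $2\pi MB(x)$. Put
$$X_0=\{B\le1/\delta,\ F\ge\delta\},\qquad X^\circ=\{B\le1/\delta,\ F\ge2\delta\},\qquad \gamma=\frac{\delta^2}{4\pi M}.$$
By Chebyshev's inequality, $\mu(X_0)\le\delta^{-2}/M$.

On the $\gamma$-neighbourhood of a nonempty fibre $X_0(x)$ we have $F\ge\delta/2$, so this neighbourhood has measure at most $4\delta^{-4}/M$. A maximal $\gamma$-separated subset of the fibre therefore has $O(\delta^{-6})$ points. Thus $X_0$ is $(5/\eta,0)$-thin, and §4.4 applies.

We have $F\le2\delta+\delta B^2+\delta^{-1}1_{X^\circ}$. The failure of (6) therefore gives
$$\int\sup_yA1_{X^\circ}(x,y)\,dx\ge2\delta^2.$$
So for a set of $x$ of measure at least $\delta^2$, there is a $y$ with $A1_{X^\circ}(x,y)\ge\delta^2$. By the Lipschitz bound, $A1_{X_0}(x,y+t)\ge\delta^2$ whenever $|t|\le\gamma/P$. Hence
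$$\mu\{A1_{X_0}\ge\delta^2\}\ge\frac{\delta^4}{2\pi MP}.\tag{15}$$
The set in (15) lies in $X_1$, since $\delta^2R\ge2\Delta$.

Define
$$\phi_0=1_{X_0},\qquad\phi_{j+1}=V_j\phi_j,\qquad\kappa_j=\|\phi_j\|_2^2/\|\phi_{j-1}\|_2^2.$$
By (11) and (15), $\|\phi_1\|_2^2\ge\delta^8/(8\pi M)$. In particular $\kappa_1\ge2\delta^{11}$.

Since $\|\phi_j\|_2^2=\langle V_{j-1}^*\phi_j,\phi_{j-1}\rangle$, Cauchy–Schwarz gives $\|V_{j-1}^*\phi_j\|_2^2\ge\kappa_j\|\phi_j\|_2^2$. Lemma 9 then yields
$$\kappa_{j+1}\ge\kappa_j-6\sqrt\eta.$$
As $6K\sqrt\eta\le\delta^{11}$, induction shows that $\kappa_j\ge\delta^{11}$ for all $j\le K$.

By (11), $\phi_K^2\le(2P)^K1_{X_K}$. Therefore
$$\mu(X_K)\ge\frac{\delta^{11K}}{M(2P)^K}\ge\frac{\eta^K}{MP^K}.$$
By (7) and (10), the projection of $X_K$ to $\Omega$ has measure at least $M^{-1/50}>1/N$. So some $w\in X_K$ satisfies the bound $A^K(F^2)(w)\le7M^{-1/2}$ of Lemma 6.

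However, $A1_{X_j}\ge\eta1_{X_{j+1}}$ for every $j$. Hence
$$A^K(F^2)(w)\ge\delta^2\eta^K\ge M^{-1/100}.$$
This is a contradiction for large $N$. ∎

## 5. Proof of Theorem 2

### Reduction to rough frequencies

Put $H=N^2$. We use the identity $1_{[a,b)}(\{t\})-(b-a)=\{t-b\}-\{t-a\}$ and the standard expansion
$$\{t\}-\frac12=-\sum_{h\le H}\frac{\sin2\pi ht}{\pi h}+O\Big(\min\Big(1,\frac1{H\|t\|}\Big)\Big).$$
Let $v(x)$ be the largest number of the points $x(\lambda_j)$, $j\le N$, in an arc of length $1/H$. Counting pairs gives $\int v(v-1)\le2N^2/H$, so $\|v\|_2\ll1$. For $n\le N$ we obtain
$$nD_n(x)\ll\sup_y\Big|\sum_{h\le H}\frac{g_n(hx)e(hy)}h\Big|+Lv(x).$$

Define
$$S(x)=\max_{n\le N}\,\max_{H'\le H}\,\sup_y\Big|\sum_{\substack{1<h\le H'\\h\text{ rough}}}\frac{g_n(hx)e(hy)}h\Big|.$$
Each $h$ is uniquely the product of a rough number and a number $h_0$ whose prime factors are all at most $L^{301}$. Thus
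$$\max_{n\le N}nD_n(x)\ll\sum_{h_0\le H}\frac{(g^*+S)(h_0x)}{h_0}+Lv(x).\tag{16}$$
Mertens' theorem gives $\sum1/h_0\ll\log L$.

We shall find $E_1,E_2\ge0$ with
$$S\ll\sqrt N\,(\sqrt L+E_1+E_2),\qquad\|E_1\|_1\ll L^{-6},\qquad\|E_2\|_2\ll1.\tag{17}$$
Dilations preserve $\mu$. So (2), (16) and (17) give
$$\max_{n\le N}nD_n\ll\sqrt N\log L\,(\sqrt L+E_1'+E_2'),$$
with $\|E_1'\|_1\ll L^{-6}$ and $\|E_2'\|_2\ll1$. Theorem 2 then follows from the inequalities of Markov and Chebyshev. It remains to prove (17).

### Decomposition

Split the rough $h\in(1,H]$ into ranges $2^T<h\le2^{2T}$, where $T\le3L$ is a power of $2$. Let $\mathcal W_T$ be the set of primes lying in some interval $(P,2P]$, where $P$ is a power of $2$ and
$$\exp\big(4\cdot10^7L\log L/T\big)\le P\le2^{T/200}.\tag{18}$$
This set may be empty. All its elements are rough.

Let $\omega_T(m)$ count the distinct prime factors of $m$ in $\mathcal W_T$. Following Ramaré, put
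$$\rho_T(h)=\sum_{p\in\mathcal W_T,\ p\mid h}\frac1{1+\omega_T(h/p)}.$$
Then $0\le\rho_T\le1$. Moreover, $\rho_T(h)=1$ if $h$ is squarefree and has a prime factor in $\mathcal W_T$. In each range we insert $1=\rho_T(h)+(1-\rho_T(h))$.

### The terms with weight $\rho_T$

Split further into ranges $Z<h\le2Z$ and $P<p\le2P$. Here $Z<H$ is a power of $2$ in $[2^T,2^{2T})$, and $P$ satisfies (18). There are $O(L^2)$ pairs $(Z,P)$ in all.

Put $M=2Z/P$. Since $2^{T/2}\le M\le N^2$, the pair $(P,M)$ satisfies the hypotheses of Proposition 5. The corresponding piece of the sum is obtained from
$$\sum_{P<p\le2P}\ \sum_{\substack{M/4<m\le M\\m\text{ rough}}}\frac{g_n(pmx)e(pmy)}{pm\,(1+\omega_T(m))}$$
by keeping the frequencies $Z<pm\le\min(2Z,H')$.

This restriction is convolution in $y$ with a Dirichlet kernel, so it increases the supremum over $y$ by a factor $O(L)$. Apply Proposition 5 with $\alpha_m=M/(4m(1+\omega_T(m)))$ on the indicated set of $m$. Each piece contributes to $S$ a function of $L^1$ norm $\ll\sqrt N\,L^{-8}$. Summing over the pieces gives the term $E_1$ in (17).

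### The terms with weight $1-\rho_T$

Here we take absolute values. The rough $h\le H$ that are not squarefree satisfy $\sum1/h\ll1$. By (2), their contribution can be put into $E_2$.

Every other $h$ that contributes in the $T$th range is a product of distinct primes from
$$\mathcal S_T=\{p:L^{301}<p\le L^{602}\}\cup\{p\notin\mathcal W_T:\ L^{301}<p\le\min(2^{2T},H)\}.$$
Put $\sigma_T=\sum_{p\in\mathcal S_T}1/p$. By Mertens' theorem and (18),
$$\sigma_T\ge\frac12,\qquad e^{\sigma_T}\ll1+\frac{\min(T,\ L\log L/T)}{\log L}.$$
This also holds when $\mathcal W_T$ is empty, since then $T\ll\sqrt{L\log L}$. Summing over the powers of two $T\le3L$ gives
$$\sum_Te^{\sigma_T}\ll\sqrt{L/\log L}.\tag{19}$$

The operator $A_T=\sigma_T^{-1}\sum_{p\in\mathcal S_T}U_p/p$ satisfies the hypotheses of Section 3. The remaining contribution to $S$ is at most
$$\sum_T\sum_{t\ge1}\frac{\sigma_T^t}{t!}\max_{n\le N}A_T^t|g_n|.$$
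Put $t_0=\frac1{10}\log L$. Apply Lemma 4 to each term, with $\theta=\theta_t$ given by
$$\theta_t=L^{1/10}\quad(t\le t_0),\qquad\theta_t=\sqrt{\log L}\quad(t>t_0).$$

For the constant terms, use $\sum_{t\le t_0}\sigma^t/t!\le2^{t_0}e^{\sigma/2}$ and (19):
$$\sum_T\sum_{t\ge1}\frac{\sigma_T^t}{t!}\,\theta_t\ll L^{1/5}\sum_Te^{\sigma_T/2}+\sqrt{\log L}\sum_Te^{\sigma_T}\ll\sqrt L.$$
For the error terms, note that $\theta_t^{-t}\le L^{-3}$ when $t>t_0$. So their total $L^2$ norm, divided by $\sqrt N$, is
$$\ll\sum_T\big(\exp(\sigma_TL^{-1/10})-1\big)+L^{-3}\sum_Te^{\sigma_T}\ll1.$$
This proves (17), and with it Theorems 2 and 1(a). ∎

## 6. Proof of Theorem 1(b)

Let $f(t)=\{t\}-\frac12$. We combine a block construction, in the spirit of [BP], with the divisor sets of Gál [Ga]. We use two-dimensional progressions because they give disjoint sets of large values, of the right measure, for different divisors.

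**Lemma 10.** There is $c>0$ such that, for all large $N$ and all $1\le\Lambda\le2\log N$, there is a nonempty set $\mathcal A$ of at most $N$ positive integers with
$$\mu\Big\{x\in\mathbb T:\Big|\sum_{n\in\mathcal A}f(nx)\Big|>c\Lambda\sqrt N\log\log N\Big\}\ge\frac{c\,|\mathcal A|}{\Lambda^2N}.$$

*Proof.* Put
$$w=\lfloor(\log N)^{1/3}\rfloor,\qquad Q=\prod_{p\le w}p^w=N^{o(1)},\qquad I=\big\lceil(\Lambda\sqrt N)^{1/2}\big\rceil,\qquad J=I^2.$$
Let $\mathcal D$ be the set of divisors of $Q$. For large $N$ we have $I\ge Q$ and $|\mathcal D|J\le N$. For $(u,v)\in\mathbb T\times\mathbb T^2$ define
$$\Phi(u,v)=\sum_{d\in\mathcal D}\ \sum_{l\in\{1,\dots,I\}^2}f\big(d(u+l\cdot v)\big).$$

Terms with different $l$ are orthogonal, and $\int f(du)f(d'u)\,du=\gcd(d,d')^2/(12dd')$. Hence
$$\|\Phi\|_2^2\le J|\mathcal D|\prod_{p\le w}\Big(1+\frac2{p-1}\Big)\ll J|\mathcal D|(\log w)^2.\tag{20}$$

Let $\mathcal D'$ consist of those $d\in\mathcal D$ that are divisible by every prime $p\le w$. Then
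$$|\mathcal D'|\ge\Big(1-\frac{\pi(w)}{w+1}\Big)|\mathcal D|\ge\frac{|\mathcal D|}2.$$
The group $\mathbb T^2$ has $d^2\prod_{p\mid d}(1-p^{-2})\ge d^2/2$ points of exact order $d$. For each $d\in\mathcal D'$, take the square of side $1/(6Id)$ centred at each such point. The centres lie in $(Q^{-1}\mathbb Z/\mathbb Z)^2$, so all these squares are disjoint. Their union $E$ satisfies $\mu(E)\gg|\mathcal D|/J$.

If $v$ lies in a square belonging to $d$, then $\|d\,l\cdot v\|\le1/6$ for every $l$. The $d$th Fourier coefficient of $\Phi(\cdot,v)$ therefore has modulus
$$\frac1{2\pi}\Big(\sum_{h\mid d}\frac1h\Big)\Big|\sum_le(d\,l\cdot v)\Big|\gg J\log w.$$
So the mean of $|\Phi|$ over $\mathbb T\times E$ is $\gg J\log w$. By (20), the mean of $|\Phi|^2$ there is $\ll(J\log w)^2$. The Paley–Zygmund inequality gives an absolute $c'>0$ with
$$\mu\{|\Phi|>c'J\log w\}\gg|\mathcal D|/J.\tag{21}$$

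As the integer $b$ tends to infinity, the law of $(x,bx,b^2x)$ converges weakly to Haar measure on $\mathbb T^3$. Since $\Phi$ is continuous almost everywhere, (21) also holds for $x\mapsto\Phi(x,(bx,b^2x))$ when $b$ is large.

For large $b$, the $|\mathcal D|J$ integers $d(1+l_1b+l_2b^2)$ are distinct. Take them as $\mathcal A$. The lemma follows because $J\asymp\Lambda\sqrt N$ and $\log w\asymp\log\log N$. ∎

Now suppose that $\sum_i\psi(2^i)^{-2}=\infty$. Choose $\Lambda_i\ge1$ with
$$\Lambda_i/\psi(2^{i+1})\to\infty,\qquad\sum_i\Lambda_i^{-2}=\infty.$$
The series still diverges when restricted to the large indices $i$ with $\Lambda_i\le i$.

For each such $i$, apply Lemma 10 with $N=2^i$ and $\Lambda=\Lambda_i$, obtaining a set $\mathcal A_i$. The set of $x$ in that lemma is a finite union of intervals. Choose a subset $E_i$ of it that has at least half its measure and is a finite union of dyadic intervals.

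We build $(n_j)$ in increasing order. For each such $i$, among the positions $2^i<j\le2^{i+1}$, place $\lfloor2^i/|\mathcal A_i|\rfloor$ consecutive blocks of the form $2^q\mathcal A_i$. Fill every other position with the next available integer. Each time, choose $q$ so large that

- the sequence remains increasing, and
- the event $\{2^qx\in E_i\}$ depends only on binary digits of $x$ beyond those used by earlier blocks.

These events are independent. The probabilities of those belonging to the index $i$ sum to $\gg\Lambda_i^{-2}$. By the second Borel–Cantelli lemma, almost every $x$ lies in infinitely many of them.

When an event with index $i$ occurs, one of the two partial sums at the ends of its block satisfies
$$\Big|\sum_{j\le n}f(n_jx)\Big|\gg\Lambda_i2^{i/2}\log i,\qquad 2^i\le n\le2^{i+1}.$$
Since $\Lambda_i/\psi(2^{i+1})\to\infty$, this proves the first assertion of Theorem 1(b). The second follows from Koksma's inequality $|\sum_{j\le n}f(n_jx)|\le nD_n(x)$. ∎
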